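\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}

\let\eps=\varepsilon
\let\sm=\smallsetminus
\newcommand{\bA}{\mathbf A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title[Hamilton cycles in cages]{Hamilton cycles in cages and in graphs with small codegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $(k,g)$-cage is a smallest $k$-regular graph of girth~$g$. It is conjectured
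that the Petersen graph is the only cage without a Hamilton cycle. We confirm this
for $g\in\{5,6,8,12\}$ and all sufficiently large~$k$. The proof rests on sparse
versions of the theorems of Dirac and Nash-Williams. For example, every large
$C_4$-free graph with $n$ vertices and minimum degree at least $(1+\eps)\sqrt{n/2}$
is Hamiltonian, and this is asymptotically best possible.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two classical sufficient conditions for the existence of a Hamilton cycle are due to
Dirac~\cite{Dirac} and Nash-Williams~\cite{NW}.

\begin{thm}[Dirac; Nash-Williams]\label{thm:classical}
Let $G$ be a graph on $n$ vertices with minimum degree $k\ge2$. If $n\le 2k$, or if
$G$ is regular and $n\le 2k+1$, then $G$ is Hamiltonian.\qed
\end{thm}

Jackson~\cite{Jackson} showed that $n\le 3k$ suffices for $2$-connected regular graphs.
In all these results a graph is Hamiltonian because it has few vertices for its degree.
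Graphs without short cycles need many more vertices, and one may ask whether the
smallest of them are still Hamiltonian.

For $k,g\ge3$ let $n(k,g)$ be the least order of a $k$-regular graph of girth~$g$. The
graphs attaining this order are the \emph{$(k,g)$-cages}; see the
surveys~\cite{EJ,Wong}. Sachs~\cite{Sachs} constructed Hamiltonian regular graphs of
every degree and girth, and a conjecture usually attributed to him states that all cages
other than the Petersen graph are Hamiltonian. For $g=3$ and $g=4$ the cages are
$K_{k+1}$ and $K_{k,k}$, and there is nothing to prove. For $g\ge5$ the difficulty is
that very few cages are known. If there is a projective plane of order $k-1$, then the
$(k,6)$-cages are the incidence graphs of such planes, and these are Hamiltonian by a
theorem of Lazebnik, Mellinger, and Vega~\cite{LMV}. For $g=5$ even the asymptotic
behaviour of $n(k,g)$ is unknown. Our main result is the following.

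\begin{thm}[Hamiltonicity of cages]\label{thm:cages}
There is an integer $k_0$ such that for $k\ge k_0$ and $g\in\{5,6,8,12\}$ every
$(k,g)$-cage is Hamiltonian.
\end{thm}

We do not settle the conjecture for the remaining girths or for small degrees. The cases
$g=5$ and $g=6$ follow from a version of Theorem~\ref{thm:classical} in which the
density of the graph is replaced by an upper bound on its codegrees. The
\emph{codegree} of two distinct vertices is the number of their common neighbours.

\begin{thm}[Graphs with small codegrees]\label{thm:codegree}
For every $\eps>0$, all sufficiently large~$n$, and all $k\ge 2$ the following holds
for every graph $G$ on $n$ vertices.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $G$ has minimum degree at least $k$ and all codegrees are at most
$(2-\eps)k^2/n$, then $G$ is Hamiltonian.
\item If $G$ is $2$-connected and $k$-regular and all codegrees are at most
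$(2+10^{-19})k^2/n$, then $G$ is Hamiltonian.
\end{enumerate}
\end{thm}

Part~(i) applies to $C_4$-free graphs with $n\le(2-\eps)k^2$, and two disjoint copies
of a polarity graph show that the constant~$2$ cannot be increased there. Two disjoint
copies of $K_{k+1}$ show that part~(ii) needs a connectivity assumption. The value of
the constant in~(ii) is immaterial, but we need it to exceed~$2$, because we use the
estimate $n(k,5)\le(2+o(1))k^2$.

The closest earlier results concern expanders. Krivelevich and Sudakov~\cite{KS} found
Hamilton cycles in $k$-regular graphs whose non-trivial eigenvalues are smaller than~$k$
in absolute value by a roughly logarithmic factor (see also~\cite{HKS}). Dragani\'c,
Montgomery, Munh\'a Correia, Pokrovskiy, and Sudakov~\cite{DMMPS} showed that a large
constant factor is enough. Brada\v c and Janzer~\cite{BJ} treat regular graphs with much
weaker expansion, provided that they are bipartite or far from bipartite. These theorems
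do not apply directly to cages. As far as is known, a cage of girth five might have a
sparse cut into two halves, or it might be close to bipartite without being bipartite.
Our proof covers these possibilities and uses none of the theorems on expanders.

The main tool is P\'osa's rotation method~\cite{Posa}. We take from~\cite{KS} the idea
of cutting a path into segments and applying the pigeonhole principle to their
arrangement. Sudakov and Vu~\cite{SV} combined this idea with a Dirac-type count of end
vertices. The division into one generic and two extremal cases is familiar from dense
graphs, and Krivelevich, Lee, and Sudakov~\cite{KLS} used it together with rotations.

In \S\ref{sec:outline} we introduce an inequality shared by all graphs under
consideration and reduce Theorems~\ref{thm:cages} and~\ref{thm:codegree} to four
propositions. The first of them is proved in \S\ref{sec:flat}. The other three rely on
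a rotation lemma from \S\ref{sec:rotation} and are proved in
\S\S\ref{sec:stability}--\ref{sec:bipartite}.

\section{Outline of the proof}\label{sec:outline}

For a graph $G=(V,E)$ we denote the adjacency matrix by~$\bA$. Given $X\subseteq V$, we
write $N(X)$ for the set of all vertices with a neighbour in~$X$. This set may
intersect~$X$. Norms of functions on $V$ refer to the counting measure.

\begin{dfn}[Flat graphs]\label{def:flat}
Let $k\ge1$, $K\in(0,3]$, and $c\in(0,1]$. A graph on $n$ vertices is
\emph{$(k,K,c)$-flat} if it has minimum degree at least $k$ and every
$f\colon V\to[0,\infty)$ satisfies
\begin{equation}\label{eq:flat}
\|\bA f\|_2^2\le k^2\Bigl(\frac Kn\|f\|_1^2+n^{-c}\|f\|_2^2\Bigr).
\end{equation}
In such a graph a set of vertices is \emph{large} if it has at least $n^{1-c/2}$ elements.
\end{dfn}

Part~\ref{it:expand} of the next fact shows that every large set has at least about
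$n/K$ neighbours. Thus for $K<2$ the large sets satisfy Dirac's condition, although
single vertices may be far from doing so.

\begin{fact}\label{fact:basic}
Let $G$ be a $(k,K,c)$-flat graph on $n$ vertices and let $X\subseteq V$ be non-empty.
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{it:degree} We have $k\ge n^c/4$.
\item\label{it:expand} If every vertex of $X$ has at least $\alpha k$ neighbours in a
set~$Z$, then
\[
\frac{K|Z|}{n}+\frac{|Z|}{n^c|X|}\ge\alpha^2 .
\]
In particular, if $X$ is large, then $|Z|\ge\alpha^2n/(K+n^{-c/2})$.
\item\label{it:sparse} The average degree of $G[X]$ is at most $k\sqrt{3|X|/n+n^{-c}}$.
\end{enumerate}
\end{fact}

\begin{proof}
For~\ref{it:degree} apply~\eqref{eq:flat} to the indicator function of a vertex. For
the other two parts apply it to $1_X$ and note that the Cauchy--Schwarz inequality gives
$(\alpha k|X|)^2\le|Z|\,\|\bA 1_X\|_2^2$ and $(2e(X))^2\le|X|\,\|\bA 1_X\|_2^2$.
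\end{proof}

The first proposition provides our examples of flat graphs.

\begin{prop}[Flatness]\label{prop:flat}
\leavevmode
\begin{enumerate}[label=\upshape(\roman*)]
\item Let $K\in(0,3]$, $k\ge2$, and let $n$ be sufficiently large. A graph on $n$
vertices with minimum degree at least $k$ and all codegrees at most $Kk^2/n$ is
$(k,K,\frac13)$-flat.
\item For every $\eps\in(0,1]$, all sufficiently large $k$, and $g\in\{5,6,8,12\}$,
every $(k,g)$-cage is $(k,2+\eps,\frac1{100})$-flat.
\end{enumerate}
\end{prop}

For $K$ close to $2$ there are two extremal structures. A $k$-regular graph on $n$
vertices is \emph{$\eta$-separable} if there is a partition $V=A\cup B$ with
$\bigl||A|-n/2\bigr|\le\eta n$ and $e(A,B)\le\eta kn$. It is \emph{$\eta$-bipartite} if
there is a partition $V=A\cup B$ with $e(A)+e(B)\le\eta kn$.

\begin{prop}[Stability]\label{prop:stability}
For all $c\in(0,1]$ and $\eps\in(0,\frac1{100}]$, the following holds for every
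non-Hamiltonian graph $G$ with sufficiently many vertices and every~$k$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $G$ is not $(k,2-\eps,c)$-flat.
\item If $G$ is $k$-regular, connected, and $(k,2+\eps,c)$-flat, then it is
$51\eps$-separable or $51\eps$-bipartite.
\end{enumerate}
\end{prop}

For the rest of the paper we fix
\[
\xi=10^{-5}\qquad\text{and}\qquad\eta=10^{-17}.
\]
In the next two propositions $c\in(0,1]$ is arbitrary and the number of vertices is
sufficiently large in terms of~$c$.

\begin{prop}[Separable graphs]\label{prop:separable}
Every $2$-connected, $k$-regular, $(k,2+\eta,c)$-flat, $\eta$-separable graph is Hamiltonian.
\end{prop}

\begin{prop}[Nearly bipartite graphs]\label{prop:bipartite}
Every $k$-regular, $(k,2+\eta,c)$-flat, $\eta$-bipartite graph is Hamiltonian.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:cages} and~\ref{thm:codegree} assuming
Propositions~\ref{prop:flat}--\ref{prop:bipartite}]
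In Theorem~\ref{thm:codegree}\,(i) we may assume $\eps\le\frac1{100}$. The statement
then follows from the first parts of Propositions~\ref{prop:flat}
and~\ref{prop:stability}.

Now put $\eps=10^{-19}$. Since $51\eps\le\eta$, Propositions~\ref{prop:stability},
\ref{prop:separable}, and~\ref{prop:bipartite} show that for every~$c$ all sufficiently
large $2$-connected, $k$-regular, $(k,2+\eps,c)$-flat graphs are Hamiltonian. Together
with Proposition~\ref{prop:flat}\,(i) this gives Theorem~\ref{thm:codegree}\,(ii). Fu,
Huang, and Rodger~\cite{FHR} proved that every cage is $2$-connected, so
Theorem~\ref{thm:cages} follows from Proposition~\ref{prop:flat}\,(ii).
\end{proof}

\section{Flatness of cages}\label{sec:flat}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
We begin with~(i). As $k\ge2$, some codegree is positive, whence $k\ge\sqrt{n/3}$.
Counting the paths of length two that start at a vertex~$v$ gives $d(v)(k-1)\le 3k^2$,
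so $d(v)\le6k$. The diagonal entries of $\bA^2$ are degrees and the other entries are
codegrees. Therefore
\[
\|\bA f\|_2^2=\langle f,\bA^2f\rangle\le\frac{Kk^2}n\|f\|_1^2+6k\|f\|_2^2 ,
\]
and $6k\le k^2n^{-1/3}$ for large~$n$.

For~(ii) we first recall the standard upper bound on the order of a cage. Let
$r\in\{2,3,5\}$. For every prime $q$ there is a $(q+1)$-regular bipartite graph of
girth $2r+2$ with $2(1+q+\dots+q^r)$ vertices, namely the incidence graph of a
projective plane, a generalised quadrangle, or a generalised hexagon
(see~\cite{Benson,EJ}). For large $k$ there is a prime $q\in[k,k+k^{2/3}]$
by~\cite{Ingham}. Deleting perfect matchings, we obtain a $k$-regular graph of girth at
least $2r+2$. Since $n(k,g)$ is increasing in~$g$ (see~\cite{ES,FHR}), this shows
\begin{equation}\label{eq:order}
n(k,2r+2)\le 2k^r+O(k^{r-1/3})
\end{equation}
and $n(k,5)\le n(k,6)\le(2+o(1))k^2$. All codegrees in a graph of girth five are at
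most~$1$, so the case $g=5$ follows from~(i).

Now let $G$ be a $(k,2r+2)$-cage on $n$ vertices. Define polynomials by $F_1(x)=x$,
$F_2(x)=x^2-k$, and $F_{j+1}(x)=xF_j(x)-(k-1)F_{j-1}(x)$. The entries of $F_j(\bA)$
count non-backtracking walks of length~$j$. By induction we have
$F_j(\lambda)=\lambda^j+O(k^{j-1})$ for $|\lambda|\le k$ and $j\le r+1$.

Because of the girth, the entries of $F_r(\bA)$ are at most~$1$, and hence those of
$F_{r+1}(\bA)$ are at most~$k$. The two matrices have disjoint supports, since $G$ has
no closed walk of length $2r+1$. So for $\Phi=F_{r+1}+kF_r$ the entries of $\Phi(\bA)$
lie in $[0,k]$. Its row sums are equal to $\Phi(k)=2k^{r+1}+O(k^r)$. If
$k=\lambda_1\ge\dots\ge\lambda_n$ are the eigenvalues of~$\bA$, then~\eqref{eq:order} yields
\[
\sum_{i\ge2}\Phi(\lambda_i)^2=\operatorname{tr}\bigl(\Phi(\bA)^2\bigr)-\Phi(k)^2
\le\Phi(k)\bigl(nk-\Phi(k)\bigr)=O(k^{2r+2-1/3}).
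\]
Thus $|\lambda_i|^r(\lambda_i+k)=O(k^{r+1-1/6})$ for all $i\ge2$. As $r\le5$, every
eigenvalue with $|\lambda_i|>k^{1-1/35}$ satisfies $|\lambda_i|=(1-o(1))k$.

Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors belonging to
these eigenvalues, including~$\lambda_1$. For every vertex $v$ we have
\[
(1-o(1))k^{2r}\,\Pi_{vv}\le\bigl(F_r(\bA)^2\bigr)_{vv}=k(k-1)^{r-1},
\]
so $\Pi_{vv}\le(2+\eps)/n$ by~\eqref{eq:order}. Since $\Pi$ is positive semidefinite,
all its entries obey this bound. Consequently,
\[
\|\bA f\|_2^2\le k^2\langle f,\Pi f\rangle+k^{2-2/35}\|f\|_2^2
\le k^2\Bigl(\frac{2+\eps}n\|f\|_1^2+n^{-1/100}\|f\|_2^2\Bigr),
\]
where the last step uses $n\le3k^5$.
\end{proof}

\section{Rotation lemma}\label{sec:rotation}

In this section we move both ends of a path independently through large sets, while
most of the path stays in a fixed order. Some edges have to be protected in the extremal
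cases, and so we work in the following setting.

\begin{setup}\label{setup}
Let $G$ be a $(k,3,c)$-flat graph on $n$ vertices and let $H$ be a subgraph of~$G$. Let
$M$ be a set of disjoint pairs of vertices of~$H$, which need not be edges of~$G$. The
vertices of $H$ not covered by $M$ are called \emph{free}. Suppose that every vertex
of~$H$ has at least $k/4$ free neighbours in~$H$.

A path or cycle in $H\cup M$ is \emph{admissible} if every pair in $M$ that meets it is
one of its edges. Let $P$ be an admissible path such that no admissible path with vertex
set $V(P)$ has an end with a free $H$-neighbour outside $V(P)$.
\end{setup}

Paths are read from left to right. If $v_1\dots v_m$ is admissible and $v_i$ is a free
$H$-neighbour of $v_m$, then the \emph{right rotation} with \emph{pivot} $v_i$ produces
the admissible path $v_1\dots v_iv_mv_{m-1}\dots v_{i+1}$. Left rotations are defined
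symmetrically.

A \emph{frame} is a sequence $\cQ=(Q_1,\dots,Q_s)$ of disjoint subpaths of $P$, each
equipped with one of its two directions. A path \emph{follows} $\cQ$ if it contains
$Q_1,\dots,Q_s$ as subpaths in this order and with these directions. An \emph{inner
vertex} of $\cQ$ is a vertex of some $Q_j$ that is not an end of~$Q_j$. For such a vertex
$z$ we write $z^-$ and $z^+$ for its predecessor and successor in $Q_j$. The vertices of
a frame are linearly ordered in the obvious way.

Suppose that a path follows $\cQ$ and that we perform a right rotation whose pivot
$z\in Q_j$ is an inner vertex. Then the new right end is $z^+$. Splitting $Q_j$ between
$z$ and $z^+$ and reversing everything after $z$, we obtain a frame followed by the new
path. \emph{Both the new end and the new frame depend only on $\cQ$ and~$z$.} The same
holds for left rotations, with $z^-$ in place of $z^+$.

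\begin{prop}[Rotation lemma]\label{prop:rotation}
Let $\eps\in(0,1]$ and let $n$ be sufficiently large in terms of $c$ and~$\eps$. Given
Setup~\ref{setup}, there are large sets $X$, $Y$ and a frame $\cQ$ such that
\begin{enumerate}[label=\upshape(\roman*)]
\item all but at most $\eps n$ vertices of $P$ are inner vertices of $\cQ$, and
\item for all $x\in X$ and $y\in Y$ some admissible path from $x$ to $y$ with vertex set
$V(P)$ follows $\cQ$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\ell=\lceil1/c\rceil$ and $\theta=\eps/(4\ell)$. We shall perform $\ell$ random
rotations at each end of~$P$. We first define functions on $V(P)$ that dominate the
distributions of the pivots and of the ends.

Write $N^*(u)$ for the set of free $H$-neighbours of~$u$. Given $v\in V(P)$, let
$\nu_0^v$ be the indicator function of~$v$, and for $i\ge1$ set
\[
\pi_i^v(z)=\sum_{u\in V(P)\colon z\in N^*(u)}\frac{\nu^v_{i-1}(u)}{|N^*(u)|}
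\qquad\text{and}\qquad
\nu_i^v(u)=\sum_{z\colon uz\in E(P)}\pi_i^v(z).
\]
Then $\|\pi_i^v\|_1\le2^{i-1}$ and $\|\nu_i^v\|_1\le2^i$. Moreover,
$\pi_i^v\le\frac4k\bA\nu_{i-1}^v$ holds pointwise, and $\|\nu_i^v\|_2\le2\|\pi_i^v\|_2$.
So~\eqref{eq:flat} gives
$\|\nu_i^v\|_2^2\le64\bigl(4^i/n+n^{-c}\|\nu_{i-1}^v\|_2^2\bigr)$. As $c\ell\ge1$, there
is a constant $C=C(c)$ with
\begin{equation}\label{eq:spread}
\|\nu_\ell^v\|_2^2\le C/n .
\end{equation}

Let $x_0$ and $y_0$ be the left and the right end of $P$. Give each $z\in V(P)$ the
weight $1/n+\sum_{i\le\ell}\pi_i^{y_0}(z)$. The total weight is at most $2^\ell$, and
by Fact~\ref{fact:basic}\,\ref{it:degree} each single weight is $o(1)$. Hence we can cut
$P$ into $m\le2^{\ell+1}/\theta+1$ subpaths of weight at most $\theta$, which we call
\emph{segments}. Each segment has at most $\theta n$ vertices. There are at most
$\Lambda=3^mm!$ frames all of whose members are segments.

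\smallskip\noindent\emph{The left end.}
Start with $P$ and the frame consisting of all segments, and repeat the following step
$\ell$ times. If $x_{i-1}$ is the current left end, choose $z_i\in N^*(x_{i-1})$ uniformly
at random. By Setup~\ref{setup} this vertex lies on~$P$. If it is an inner vertex of the
current frame, rotate with pivot $z_i$, update the frame, and call the new left end~$x_i$.
Otherwise the process fails.

The current frame covers $V(P)$ and has at most $m+\ell$ members, so the probability of
failure is at most $8\ell(m+\ell)/k=o(1)$. In a successful step $x_iz_i$ is an edge of
the original path~$P$. It follows by induction that the probability of reaching step~$i$
and choosing $z_i=z$ is at most $\pi_i^{x_0}(z)$, and that the probability of completing
step $i$ with $x_i=u$ is at most $\nu_i^{x_0}(u)$.

After a successful run, discard all pieces of segments that contain a pivot. There is a
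frame $\cQ'$, consisting of all but at most $\ell$ segments, which arises in this way
with probability at least $1/(2\Lambda)$. Let $X$ be the set of possible values of
$x_\ell$ in this event. By~\eqref{eq:spread},
\begin{equation}\label{eq:large}
\frac1{2\Lambda}\le\sum_{x\in X}\nu_\ell^{x_0}(x)\le\sqrt{C|X|/n},
\end{equation}
so $X$ is large. For each $x\in X$ fix an admissible path $P_x$ from $x$ to $y_0$ that
has vertex set $V(P)$ and follows~$\cQ'$.

\smallskip\noindent\emph{The right end.}
We now run the same process with right rotations, starting with $y_0$ and $\cQ'$. The
new end and the new frame are determined by the old frame and the pivot. Therefore a
single sequence of pivots serves all paths $P_x$ simultaneously.

This time the process also fails if a pivot lies in one of the at most $\ell$ segments
missing from~$\cQ'$. The distribution of the $i$-th pivot is dominated by $\pi_i^{y_0}$.
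So the probability of this event is at most the total weight of these segments, which is
at most $\ell\theta\le1/4$. Thus the process succeeds with probability at least $1/2$.
Again we discard all pieces of segments containing a pivot and fix a frame $\cQ$ that
arises with probability at least $1/(2\Lambda)$. As in~\eqref{eq:large}, the set $Y$ of
corresponding right ends is large. This proves~(ii). Finally, at most
$2\ell\theta n+2m\le\eps n$ vertices of $P$ fail to be inner vertices of~$\cQ$.
\end{proof}

One more rotation at each end gives sets whose density is an absolute constant.

\begin{cor}\label{cor:rotation}
Given Setup~\ref{setup} with $n$ sufficiently large in terms of $c$, there are sets $X'$
and $Y'$ of at least $n/200$ vertices each such that any $x\in X'$ and $y\in Y'$ are the
ends of an admissible path with vertex set $V(P)$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:rotation} with $\eps=10^{-4}$. By
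Fact~\ref{fact:basic}\,\ref{it:expand}, each of $X$ and $Y$ has at least $n/49$ free
$H$-neighbours, and all of them lie on~$P$. Let $Z_X$ and $Z_Y$ consist of those that are
inner vertices of~$\cQ$, so that $|Z_X|,|Z_Y|\ge n/50$. Comparing the medians of these
two sets, we find subsets $Z_X'$ and $Z_Y'$ of size at least $n/200$, one of which
entirely precedes the other.

Given $z\in Z_X'$ and $w\in Z_Y'$, take a path as in
Proposition~\ref{prop:rotation}\,(ii) whose left end is an $H$-neighbour of $z$ and whose
right end is an $H$-neighbour of~$w$. Perform a left rotation with pivot $z$ and then a
right rotation with pivot~$w$. The resulting ends are $z^-$ and $w^+$ if $z<w$, and they
are $z^-$ and $w^-$ if $w<z$. The same alternative occurs for all pairs $(z,w)$, and the
corollary follows.
\end{proof}

\section{Stability}\label{sec:stability}

\begin{proof}[Proof of Proposition~\ref{prop:stability}]
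Let $G$ be non-Hamiltonian and $(k,K,c)$-flat, where $K=2-\eps$ or $K=2+\eps$. In the
first case Fact~\ref{fact:basic}\,\ref{it:expand}, applied with $X=Z$ equal to a
component, shows that every component has more than $n/2$ vertices. So in both cases we
may assume that $G$ is connected.

Let $P$ be a longest path. Then no cycle has vertex set $V(P)$, and Setup~\ref{setup}
holds with $H=G$ and $M=\varnothing$. Apply Proposition~\ref{prop:rotation} with $\eps/8$
in place of $\eps$, and let $U$ be the set of inner vertices of~$\cQ$. Define
\[
S=\{s\in V\colon\text{for every $x\in X$ some path from $x$ to $s$ has vertex set $V(P)$}\}.
\]
Then $Y\subseteq S$ and $N(S)\subseteq V(P)$. Moreover,
\begin{equation}\label{eq:S}
S\cap N(X)=\varnothing\qquad\text{and}\qquad\{z^+\colon z\in N(Y)\cap U\}\subseteq S,
\end{equation}
where the inclusion comes from a right rotation.

If $K=2-\eps$, then $|N(X)|,|N(Y)|\ge(\frac12+\frac\eps8)n$ by
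Fact~\ref{fact:basic}\,\ref{it:expand}. The second part of~\eqref{eq:S} gives
$|S|\ge n/2$, contrary to the first part. This proves~(i).

From now on $G$ is $k$-regular and $K=2+\eps$. Then
\begin{equation}\label{eq:half}
|N(Z)|\ge(\tfrac12-\eps)n\qquad\text{for every large set } Z .
\end{equation}
Put $R=U\cap\{z^+\colon z\in N(Y)\cap U\}$. By~\eqref{eq:S} and~\eqref{eq:half} we have
$R\subseteq S$ and
\begin{equation}\label{eq:sizes}
(\tfrac12-3\eps)n\le|R|\le|S|\le(\tfrac12+\eps)n,
\qquad\text{whence}\qquad|S\sm R|\le4\eps n .
\end{equation}
We locate the neighbours of $R$ by means of the sets
\[
S^-=\{z\in U\colon z^+\in S\}\qquad\text{and}\qquad S^+=\{z\in U\colon z^-\in S\}.
\]

\begin{clm}\label{clm:second}
Let $s\in R$ and let $z\in U$ be a neighbour of $s$. If $z<s$, then $z\in S^-$, and if
$z>s$, then $z\in S^+$.
\end{clm}

\begin{proof}
Choose $y\in Y$ adjacent to $s^-$. For $x\in X$ take a path from $x$ to $y$ that has
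vertex set $V(P)$ and follows~$\cQ$, and perform the right rotation with pivot $s^-$.
This reverses the part from $s$ to $y$ and makes $s$ the right end. The successor of $z$
on the new path is $z^+$ if $z<s^-$, and it is $z^-$ if $z>s$. A second rotation with
pivot $z$ shows that this successor belongs to~$S$. In the remaining case $z=s^-$ we have
$z^+=s\in S$.
\end{proof}

In particular,
\begin{equation}\label{eq:NR}
N(R)\cap U\subseteq S^-\cup S^+\qquad\text{and}\qquad|N(R)\sm U|\le\eps n .
\end{equation}
We distinguish two cases according to the size of $D=\{z\in R\colon z^+\in R\}$.

Suppose first that $|D|\le20\eps n$. Each of $R\cap S^-$ and $R\cap S^+$ has at most
$|D|+|S\sm R|\le24\eps n$ elements. By~\eqref{eq:NR} we get
$2e(R)\le k|R\cap N(R)|\le48\eps kn$, and hence
\[
e(R,V\sm R)=k|R|-2e(R)\ge(\tfrac12-51\eps)kn .
\]
As $G$ has $kn/2$ edges, it is $51\eps$-bipartite.

Suppose now that $|D|>20\eps n$. Choose $p\in D$ such that at least $9\eps n$ elements of
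$D$ lie on either side of~$p$.

\begin{clm}\label{clm:shift}
Each of the sets $\{z\in R\sm S^+\colon z>p\}$ and $\{z\in R\sm S^-\colon z<p\}$ has at
most $\eps n$ elements.
\end{clm}

\begin{proof}
Assume that the first set is bigger. Divide the part of $U$ after $p$ into at most
$2/\eps$ intervals of at most $\eps n$ vertices each. For one of these intervals $I$ the
set $Z=(I\cap R)\sm S^+$ has at least $\eps^2n/2$ elements and is therefore large. By
Claim~\ref{clm:second}, all but at most $2\eps n$ vertices of $N(Z)$ belong to
\[
T=\{z\in S^-\colon z<\min I\}\cup\{z\in S^+\colon z>\max I\}.
\]
The maps $z\mapsto z^+$ on the first part of $T$ and $z\mapsto z^-$ on the second part
combine to an injection into~$S$. Thus $|T|\le(\frac12+\eps)n$.

The set $\{s\in D\colon s<p\}$ is contained in $T\cap R$. None of its vertices has a
neighbour in~$Z$, since by Claim~\ref{clm:second} such a neighbour would lie in $S^+$.
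Consequently,
\[
|N(Z)|\le2\eps n+(\tfrac12+\eps)n-9\eps n<(\tfrac12-\eps)n ,
\]
contrary to~\eqref{eq:half}.

For the second set we take $I$ before $p$ and $Z=(I\cap R)\sm S^-$. Now
$\{s^+\colon s\in D,\ s>p\}$ is a subset of $T\cap R$ without neighbours in~$Z$, and we
reach the same contradiction.
\end{proof}

By Claim~\ref{clm:shift} and~\eqref{eq:sizes}, all but at most $5\eps n$ vertices
$z\in R$ with $z<p$ belong to $D$, and all but at most $5\eps n$ vertices $z\in R$ with
$z>p$ satisfy $z^-\in D$. Hence $|D|\ge|R|-11\eps n$. Both $S^-$ and $S^+$ have at most
$|R|+4\eps n$ elements, at least $|D|$ of which lie in~$R$. So~\eqref{eq:NR} gives
$|N(R)\sm R|\le31\eps n$, and therefore $e(R,V\sm R)\le31\eps kn$. In view
of~\eqref{eq:sizes}, the graph $G$ is $51\eps$-separable.
\end{proof}

\section{Separable graphs}\label{sec:separable}

\begin{proof}[Proof of Proposition~\ref{prop:separable}]
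Start with a partition witnessing that $G$ is $\eta$-separable. While some vertex has
fewer than $k/3$ neighbours in its own class, move it to the other class. Each move
decreases the number of crossing edges by more than $k/3$, so there are at most $3\eta n$
moves. We arrive at a partition $V=A\cup B$ such that $|A|,|B|\le(\frac12+4\eta)n$ and
$e(A,B)\le\eta kn$, and both $G[A]$ and $G[B]$ have minimum degree at least $k/3$.

Since $G$ is $2$-connected, there are disjoint edges $a_1b_1$ and $a_2b_2$ with
$a_1,a_2\in A$ and $b_1,b_2\in B$. By symmetry it suffices to find a Hamilton path from
$a_1$ to $a_2$ in $H=G[A]$.

At most $\eta n/\xi$ vertices of $A$ have more than $\xi k$ neighbours in $B$. So every
$X'\subseteq A$ with $|X'|\ge n/200$ has a large subset all of whose vertices have degree
at least $(1-\xi)k$ in~$H$. Fact~\ref{fact:basic}\,\ref{it:expand} yields
\begin{equation}\label{eq:joinedA}
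|N_H(X')|\ge\frac{(1-\xi)^2n}{2+2\eta}>|A|-\frac n{200}.
\end{equation}
The same fact with $\alpha=1/3$ shows that each component of $H$ has at least $n/20$
vertices. Thus $H$ is connected by~\eqref{eq:joinedA}.

Let $M=\{a_1a_2\}$ and let $P$ be a longest path in $H\cup M$ that uses the edge $a_1a_2$.
Then Setup~\ref{setup} holds. By~\eqref{eq:joinedA} there is an edge of $H$ between the
sets $X'$ and $Y'$ from Corollary~\ref{cor:rotation}. It closes a cycle with vertex set
$V(P)$ that uses $a_1a_2$. If $V(P)\ne A$, then some vertex of this cycle has an
$H$-neighbour outside the cycle. Deleting a cycle edge other than $a_1a_2$ at this vertex,
we would obtain a longer path through $a_1a_2$. So $V(P)=A$, and removing $a_1a_2$ from
the cycle leaves the required path.
\end{proof}

\section{Nearly bipartite graphs}\label{sec:bipartite}

The proof has three steps. We choose a bipartition whose imbalance can be corrected by a
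matching. Next we cover this matching and all atypical vertices by disjoint paths.
Finally we treat these paths as protected edges and merge the cycles of a $2$-factor.
Using a factor to control the sides on which the ends of a path lie is a familiar device
for rotations in bipartite graphs; see~\cite{Frieze,KLS}.

\begin{proof}[Proof of Proposition~\ref{prop:bipartite}]
\emph{Step 1: The bipartition.}
Since $G$ is regular, every partition $V=A\cup B$ satisfies
\begin{equation}\label{eq:imbalance}
k\bigl(|A|-|B|\bigr)=2\bigl(e(A)-e(B)\bigr).
\end{equation}
Choose a partition that maximises $e(A,B)-\frac k6\bigl||A|-|B|\bigr|$, labelled so that
$t=|A|-|B|\ge0$. Comparing it with a partition witnessing that $G$ is $\eta$-bipartite
and using~\eqref{eq:imbalance}, we get $e(A)+e(B)\le2\eta kn$ and $t\le4\eta n$.

Moving a single vertex does not increase the maximised quantity. Therefore every vertex
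has at least $k/3$ neighbours in the opposite class. For the same reason $G[A]$ has
maximum degree at most $k/3$ if $t\ge2$. Since $e(A)\ge kt/2$, there is a matching $M_0$
with exactly $t$ edges in $G[A]$. This is clear for $t\le1$, and for $t\ge2$ it follows
from Vizing's theorem.

\smallskip\noindent\emph{Step 2: Covering the atypical vertices.}
Let $W_0$ consist of the vertices of $M_0$ and all vertices with more than $\xi k$
neighbours in their own class. Then $|W_0|\le5\eta n/\xi$. By
Fact~\ref{fact:basic}\,\ref{it:sparse},
\begin{equation}\label{eq:thin}
\text{every set of at most $10\eta n/\xi$ vertices induces average degree at most $\xi k$.}
\end{equation}
Starting from $W_0$, add one vertex at a time that has more than $\xi k$ neighbours in
the current set. After $|W_0|$ steps we would contradict~\eqref{eq:thin}. So the process
stops at a set $W\supseteq W_0$ with $|W|\le10\eta n/\xi$ such that every vertex outside
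$W$ has at most $\xi k$ neighbours in~$W$.

\begin{clm}\label{clm:forest}
There is a union $F\subseteq G$ of vertex-disjoint paths such that
\begin{enumerate}[label=\upshape(\roman*)]
\item $M_0\subseteq F$, and all other edges of $F$ join $A$ to $B$,
\item the vertices of degree two in $F$ are precisely those of $W$, and
\item every vertex of $G$ has at most $k/100$ neighbours of degree one in $F$.
\end{enumerate}
\end{clm}

\begin{proof}
Partition $V$ into \emph{units}: each edge of $M_0$ is a unit, and every other vertex is
a unit by itself. By~\eqref{eq:thin}, in every non-empty family of units inside $W$ there
is a unit sending at most $2\xi k$ edges to the others. Hence we can order the units
inside $W$ so that each sends at most $2\xi k$ edges to earlier ones. We place the
remaining units at the end. Then every vertex has at most $2\xi k$ neighbours that lie in
$W$ and in a unit preceding its own.

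Start with $F=M_0$ and go through the vertices $v\in W$ in the order of their units. As
long as $v$ has degree less than two in $F$, let it pick a vertex $z$ and add $vz$
to~$F$. A unit is \emph{used} once one of its vertices has been picked. The vertex $z$ is
chosen uniformly at random among those neighbours of $v$ that lie in the opposite class
and in a later, unused unit. We abort as soon as some vertex has more than $k/100$
neighbours in used units. Until then every pick is made from at least
$k/3-2\xi k-k/100\ge k/4$ candidates.

Fix $u\in V$ and let $Z$ be the union of all units meeting $N(u)$, so that $|Z|\le2k$.
For $u$ to cause an abort, more than $k/200$ picks have to fall into~$Z$. Given any
history, a pick of $v$ falls into $Z$ with probability at most $4/k$ times the number of
neighbours of $v$ that lie in $Z$ and in later units. Each $v\in W$ makes at most two
picks, so these bounds sum to at most $2k\cdot2\xi k\cdot2\cdot4/k=32\xi k$. Hence for
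$j=\lceil k/200\rceil$ the probability that at least $j$ picks fall into $Z$ is at most
\[
\frac{(32\xi k)^j}{j!}\le(6400\,\mathrm e\,\xi)^j\le2^{-k/200}.
\]
By Fact~\ref{fact:basic}\,\ref{it:degree} and the union bound, some run of the process is
never aborted.

In such a run every unit is picked at most once, and only from an earlier unit. So
contracting the edges of $M_0$ turns $F$ into a forest. The vertices of $W$ end up with
degree two, and all other vertices have degree at most one. This gives~(i) and~(ii).
Part~(iii) holds because every vertex of degree one lies in a used unit.
\end{proof}

\smallskip\noindent\emph{Step 3: Merging cycles.}
Let $H$ be the bipartite graph $G[A\sm W,B\sm W]$, and let $M$ consist of the pairs of
ends of the non-trivial paths in~$F$. It suffices to find an admissible Hamilton cycle in
$H\cup M$, because we can then replace the pairs in $M$ by the corresponding paths. Every
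vertex of $H$ has at least $(1-2\xi)k$ neighbours in~$H$, and at least $0.98k$ of them
are free.

Fact~\ref{fact:basic}\,\ref{it:expand} has two consequences for $H$. First, a large set
on one side has at least $(1-2\xi)^2n/(2+2\eta)>|A|-n/200$ neighbours in $H$. Thus
\begin{equation}\label{eq:joined}
\text{any two sets of $n/200$ or more vertices on opposite sides are joined in $H$.}
\end{equation}
Second, we may take $X$ to be the bigger and $Z$ the smaller side of a component of~$H$.
This gives $|Z|\ge n/3$, and so $H$ is connected.

Put $b(v)=2-d_F(v)$. Then $b$ vanishes on $W$, equals $1$ on the vertices covered by~$M$,
and equals $2$ on the free vertices. Since $F$ has $t$ edges inside $A$ and none
inside~$B$,
\[
\sum_{v\in A}b(v)=2|A|-2t-e_F(A,B)=2|B|-e_F(A,B)=\sum_{v\in B}b(v).
\]
Replace every vertex $v$ of $H$ by $b(v)$ copies, with copies of adjacent vertices being
adjacent. The result is a balanced bipartite graph with at most $n$ vertices on each side.
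If it had no perfect matching, then by Hall's theorem there would be a set of
$j\le(n+1)/2$ vertices on one of the sides with fewer than $j$ neighbours. But these
vertices are copies of at least $j/2$ vertices of~$H$. By
Fact~\ref{fact:basic}\,\ref{it:expand}, the copies of their free neighbours number at least
\[
\frac{2\cdot0.98^2}{(2+\eta)/n+2n^{-c}/j}>j .
\]
So a perfect matching exists. Its projection to $H$, together with $M$, is a $2$-regular
spanning multigraph $\cC$ on $V(H)$. The components of $\cC$ are cycles, possibly of
length two, and every vertex is incident with an edge of $\cC$ that comes from~$H$.

Deleting such an edge from a component of $\cC$ gives an admissible path. Let $P$ be a
longest admissible path whose vertex set is a union of components of~$\cC$. Suppose that
an end of an admissible path with vertex set $V(P)$ had an $H$-neighbour $z\notin V(P)$.
Then we could open the component containing $z$ at~$z$ and append it, contrary to the
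choice of $P$. Hence Setup~\ref{setup} holds.

As $V(P)$ is a union of components of $\cC$, the sums of $b$ over $V(P)\cap A$ and over
$V(P)\cap B$ agree. In an admissible path with vertex set $V(P)$, all edges outside $M$
join $A$ to~$B$. An end $v$ is incident with $b(v)-1$ of these edges, and every other
vertex $v$ with $b(v)$ of them. Therefore the two ends lie on opposite sides.

It follows that the sets $X'$ and $Y'$ from Corollary~\ref{cor:rotation} lie on opposite
sides. By~\eqref{eq:joined} there is an admissible cycle with vertex set $V(P)$. If
$V(P)\ne V(H)$, then some edge $uv$ of $H$ joins this cycle to a further component
of~$\cC$. Opening the two cycles at $u$ and $v$, by deleting edges that come from $H$, we
would obtain a path contradicting the choice of~$P$. So $V(P)=V(H)$, and we have found an
admissible Hamilton cycle in $H\cup M$.
\end{proof}

\end{document}
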